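\documentclass[11pt]{amsart}
\usepackage{mathrsfs,amsmath,amsthm,amssymb}

\title[Sewing open and closed TCFTs]{Sewing open and closed topological conformal field theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\K}{\mathbb K}
\newcommand{\one}{\mathbf 1}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\sO}{\mathscr O}
\newcommand{\sC}{\mathscr C}
\newcommand{\OC}{\mathscr{OC}}
\newcommand{\Call}{\mathscr C^{\mathrm{all}}}
\newcommand{\OCall}{\mathscr{OC}^{\mathrm{all}}}
\newcommand{\sD}{\mathscr D}
\newcommand{\sE}{\mathscr E}
\newcommand{\sM}{\mathscr M}
\newcommand{\sP}{\mathscr P}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\Bord}{\mathrm{Bord}}
\newcommand{\HH}{\mathbf{HH}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\DeclareMathOperator{\Fun}{Fun}
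\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Arc}{Arc}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{ucorollary}{Corollary}
\newtheorem*{udefinition}{Definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{subsection}

\begin{document}

\begin{abstract}
Costello associated to a Calabi-Yau $A_\infty$ category a universal open-closed field theory, defined on the surfaces which satisfy a positive boundary condition. We describe all the other open-closed theories, and we remove the boundary condition. An open-closed theory is equivalent to an open theory, a closed theory, and a map of positive boundary closed theories from the Hochschild complex of the first to the second. A theory extends to all surfaces, closed ones included, exactly when its pairing on closed states is perfect, and the space of extensions is then contractible. For the universal theory this happens exactly when the category is smooth. The statements about field theories are proved for oriented manifolds of every dimension $n\ge2$, with arbitrary D-branes and tangential structure, and with values in any presentably symmetric monoidal $\infty$-category.
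\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A topological string theory has an open sector and a closed sector. In the $A$ model these are the Fukaya category and Gromov-Witten theory. In the $B$ model the open sector is the category of perfect complexes on a Calabi-Yau variety. Kontsevich's approach to mirror symmetry \cite{Kon} rests on the expectation that the open sector determines the closed one.

Costello \cite{Cos} gave this expectation a precise form. He proved that open topological conformal field theories (TCFTs) correspond to Calabi-Yau $A_\infty$ categories, that each has a universal open-closed extension, and that the closed states of this extension are the Hochschild chains. Barkan, Steinebrunner and Zhang \cite{BSZ} have since constructed the universal extension, for one D-brane, with values in a general symmetric monoidal $\infty$-category.

These theorems leave two questions. They single out one open-closed theory, and do not say what the others are. They also exclude some surfaces, among them all closed surfaces and the disc which would give a unit for the closed states, and do not say when these can be put back. We answer both questions. The arguments use nothing special to surfaces, so we give them in every dimension.

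\subsection{Open, closed and open-closed theories}

Fix $n\ge2$. Let $\OCall$ be the $\infty$-category whose objects are compact oriented $(n-1)$-manifolds, possibly with boundary, and whose morphism spaces are the moduli spaces $\coprod B\mathrm{Diff}(W)$ of oriented bordisms with corners. The boundary of a bordism has an incoming part, an outgoing part and a free part. Disjoint union, written $\otimes$, is a symmetric monoidal structure.

The manifolds may carry \emph{decorations}, in a sense made precise in section \ref{sec:dec}. Examples are a labelling of the free boundary by a set $\Lambda$ of D-branes, a tangential structure, and Costello's twist by a power of the determinant line. For $n=2$ the morphism spaces have the homotopy types of moduli stacks of Riemann surfaces.

An object is \emph{closed} if it has no boundary, and \emph{open} if each of its components has boundary. We use four subcategories of $\OCall$.
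\begin{itemize}
\item $\OC$ has all objects, and the bordisms each of whose components meets the incoming or the free boundary. This is the positive boundary condition.
\item $\sO$ is the full subcategory of $\OC$ on the open objects.
\item $\Call$ has the closed objects, and the bordisms without free boundary.
\item $\sC=\Call\cap\OC$.
\end{itemize}
Let $\V$ be a presentable symmetric monoidal $\infty$-category whose tensor product preserves colimits in each variable, such as the derived category $D(\K)$ of a field.

\begin{udefinition}
An open, closed or open-closed theory is a symmetric monoidal functor to $\V$ from $\sO$, $\sC$ or $\OC$ respectively. A full closed or full open-closed theory is one defined on $\Call$ or $\OCall$.
\end{udefinition}

A map of theories is a monoidal natural transformation. For a closed object $N$ the bent cylinder $\ev_N:N^\vee\otimes N\to\one$ lies in $\sC$. A closed theory $Z$ is \emph{non-degenerate} if, for every $N$, the pairing $Z(\ev_N)$ is perfect, that is, exhibits $Z(N^\vee)$ as a dual of $Z(N)$.

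\subsection{Statement of the main results}

Write $i:\sO\to\OC\leftarrow\sC:j$ for the inclusions and $i_!$ for left Kan extension.

\begin{thmA}
\begin{enumerate}
\item For every open theory $A$, the functor $i_!A$ is an open-closed theory with open part $A$. Its closed part $\HH(A)=j^*i_!A$ is given on a connected manifold $N$ by
\begin{equation}\label{eq:HH}
\HH(A)(N)=\colim_{(S,\ell)}A(N_{S,\ell}).
\end{equation}
Here $S$ runs over the non-empty finite subsets of $N$, the manifold $N_S$ is the complement of small discs around $S$, and $\ell$ runs over the decorations of the bordism $N_S\to N$ which fills in the discs.

\item The $\infty$-category of open-closed theories is equivalent to that of triples
\[
\bigl(A,\ Z,\ \phi:\HH(A)\to Z\bigr),
\]
where $A$ is an open theory, $Z$ is a closed theory and $\phi$ is a map of closed theories. Likewise, full open-closed theories are equivalent to triples in which $Z$ is a full closed theory and $\phi$ is a map $\HH(A)\to Z|_{\sC}$.

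\item The space of extensions of a closed theory to a full closed theory is contractible if the theory is non-degenerate, and empty otherwise. The space of extensions of an open-closed theory to a full one is contractible if its closed part is non-degenerate, and empty otherwise.
\end{enumerate}
\end{thmA}

The equivalence in (2) sends a theory to its open part, its closed part, and the map induced by the counit of $i_!\dashv i^*$.

\begin{ucorollary}
Let $\A$ be a unital Calabi-Yau $A_\infty$ category of dimension $d$ over a field of characteristic zero.
\begin{enumerate}
\item[(a)] Open-closed TCFTs with open part $\A$ are equivalent to closed TCFTs of dimension $d$ equipped with a map of closed TCFTs from the Hochschild complex of $\A$. The same holds for full theories.
\item[(b)] The universal open-closed TCFT of $\A$ extends to all surfaces if and only if $\A$ is homologically smooth. The extension is then unique up to a contractible choice.
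\end{enumerate}
\end{ucorollary}

Presentability of $\V$ is only a convenience. A symmetric monoidal $\infty$-category with colimits of given shapes, compatible with $\otimes$, has a monoidal full embedding into a presentable one which preserves these colimits \cite[4.8.1.10]{HA}, in a larger universe if necessary. So it suffices to have enough colimits to compute \eqref{eq:HH}. For undecorated surfaces geometric realisations are enough, and part (3) needs no colimits at all.

Theorem A takes the open and closed theories as given. We do not prove an algebraic description of either; for the open theories in the corollary we rely on \cite{Cos}.

\subsection{Relation with earlier extension theorems}

For $n=2$ and chain complexes in characteristic zero, part (1) is parts (2) and (3) of Costello's main theorem. A different construction of the operations is due to Kontsevich and Soibelman \cite{KS}, and an integral version to Wahl and Westerland \cite{WW}. For $n=2$, no decorations and general $\V$, part (1) is the main theorem of \cite{BSZ}, where the version with D-branes is expected but not proved.

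In the language of part (2), these results construct the initial object $(\HH(A),\id)$ of the category of extensions of $A$. Part (2) identifies the whole category. The idea of computing the Kan extension from spaces of embeddings and arcs comes from \cite{BSZ}. That paper uses the contractibility of arc complexes of surfaces. We use an argument with divergence-free vector fields, which works in every dimension.

\subsection{Relation with the sewing theorem of Moore-Segal and Lazaroiu}

Take $n=2$, one D-brane, and let $\V$ be the ordinary category of vector spaces. Then $A$ is a symmetric Frobenius algebra, a full closed theory is a commutative Frobenius algebra $Z$, and $\phi$ is a map $A/[A,A]\to Z$ which preserves the coproduct, the counit and the pairing. The first two conditions say that the transpose of $\phi$ is a unital homomorphism from $Z$ to the centre of $A$. The third is the Cardy condition.

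So in this case part (2) is the theorem of Moore-Segal \cite{MS} and Lazaroiu \cite{Laz}; see also \cite{LP}. In general it says that all the higher homotopies relating the two sectors are contained in the single map $\phi$.

\subsection{Relation with the cobordism hypothesis}

That a smooth and proper Calabi-Yau category should give a theory on all surfaces is explained in \cite{KS}, and it follows from the cobordism hypothesis, whose proof is sketched in \cite{Lur}. The problem of extending a positive boundary TCFT to a full one is raised in \cite[\S2]{CT}. Part (3) solves it for arbitrary theories, which need not come from a category or extend to higher codimension.

Some cases of part (3) are known. For surfaces and vector spaces see \cite{Oca}. For closed theories with values in a Picard $\infty$-groupoid it is the positive boundary theorem of \cite[\S6]{GMTW}. Full extensions for pivotal finite tensor categories are constructed in \cite{MW}, and a different approach to theories of surfaces, through modular $\infty$-operads, is described in \cite{Ste}.

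The closest precedent is the analogue of (3) for $n=1$, which is the main step in Harpaz's proof \cite{Har} of the one-dimensional cobordism hypothesis. We follow the plan of Lurie and Harpaz: pass to manifolds and $\pi_0$-surjective embeddings, restrict to discs, and use the uniqueness of units. Proposition \ref{prop:unfold} takes the place of Harpaz's quasi-unital $\infty$-categories.

\subsection{Outline of the proof of theorem A}

Each part combines a formal statement from section \ref{sec:alg} with the contractibility of a space of choices, proved in section \ref{sec:geo}. For (1) the choice is a non-empty system of arcs from a closed boundary component to the free boundary. For (2) it is a neighbourhood of the open and free boundary. For (3) it is a non-empty collection of discs in each component of a manifold.

\section{Examples and applications}

In this section $n=2$ and $\V=D(\K)$, with $\K$ of characteristic zero.

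\subsection{Calabi-Yau categories}

We deduce the corollary. By \cite[Theorem A(1)]{Cos} and section \ref{sec:twist}, $\A$ defines an open theory. By section \ref{sec:pf1}, the value of $\HH(\A)$ on the circle is the Hochschild complex. So (a) is a case of theorem A(2).

For (b) we use one more known fact. The operation of the annulus with two incoming circles is, up to sign, the Mukai pairing on $HH_*(\A)$; see \cite{CT}, and \cite[Proposition 5.22]{She} for the chain level formula. We show in the appendix that this pairing is perfect if and only if $\A$ is smooth. Now apply theorem A(3).

Some categories have no full extension at all. Let $\A$ have infinitely many objects, each with endomorphisms $\K$, and no other morphisms. The pairing on $HH_0(\A)$ has infinite rank. The map $\phi$ preserves pairings, so it cannot land in the closed states of a full theory, which have finite-dimensional homology.

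\subsection{The $A$ and $B$ models}

The category of perfect complexes on a smooth projective Calabi-Yau variety is smooth. Hence the $B$ model TCFT built from a Calabi-Yau $A_\infty$ model of this category extends canonically to all surfaces. In particular it determines cocycles on the moduli spaces of closed surfaces.

In the $A$ model the closed sector is given independently of the open one. Theorem A says that an open-closed theory joining them amounts to the map $\phi$. It also gives the following uniqueness statement. The closest result for Fukaya categories, at the level of homology, is in \cite{Gan}.

\begin{proposition}
Let $\A$ be smooth and non-zero, and let $\Phi$ be a full open-closed TCFT with open part $\A$. If the ring $H_*(\Phi(S^1))$ has no idempotents other than $0$ and $1$, then $\Phi$ is canonically equivalent to the full extension of the universal theory.
\end{proposition}

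\begin{proof}
The theory $\HH(\A)$ is non-degenerate and $\phi$ preserves pairings, so $\phi$ is injective on homology. The unit of $HH_*(\A)$ is non-zero, because it acts as the identity on $\A$. Its image is a non-zero idempotent, hence the unit. By lemma \ref{lem:invertible}, $\phi$ is an equivalence. Now use parts (2) and (3) of theorem A.
\end{proof}

\subsection{Notation}

From now on, categories, limits and colimits are meant in the $\infty$-categorical sense, and ``monoidal'' means symmetric monoidal. We call a lax monoidal functor \emph{strong} if its structure maps, including the unit map, are equivalences. A monoidal category is \emph{rigid} if every object has a dual. We write $\sX(x,y)$ for a mapping space.

\section{The bordism categories in more detail}

\subsection{Bordisms and embeddings}

Let $\Bord$ be the undecorated category of oriented $n$-dimensional bordisms with free boundary, as constructed in \cite[\S2]{BSZ}. We use the following result from that section.

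\begin{theorem}[Barkan-Steinebrunner-Zhang]\label{thm:slice}
The slice $\Bord_{X/}$ is equivalent to the category whose objects are the bordisms with incoming boundary $X$, and whose morphisms are the spaces $\Emb_X(T,W)$ of embeddings which fix $X$, preserve the free boundary, and have a bordism as complement. The slice $\Bord_{/X}$ is opposite to the corresponding category of bordisms with outgoing boundary $X$. For $X=\emptyset$ these equivalences are monoidal.
\end{theorem}

The equivalence sends a factorisation of $W$ to the inclusion of the piece adjacent to $X$.

\subsection{Decorations}\label{sec:dec}

\begin{definition}\label{def:dec}
A decorated bordism category is a small rigid category $\OCall$ with a conservative monoidal functor $p:\OCall\to\Bord$ satisfying the following conditions.
\begin{enumerate}
\item For every $X$, the functor $\OCall_{X/}\to\Bord_{pX/}$ is a right fibration and $\OCall_{/X}\to\Bord_{/pX}$ is a left fibration. We call the fibre over $W$ the space of decorations of $W$ extending $X$.
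\item For either kind of slice, $\otimes$ identifies pairs of decorations of $W$ and $W'$, extending $X$ and $X'$, with decorations of $W\amalg W'$ extending $X\otimes X'$.
\item Every decomposition of $pX$ as a disjoint union lifts to a decomposition of $X$ as a tensor product.
\end{enumerate}
\end{definition}

Condition (1) says that a decoration restricts to the pieces when a bordism is cut in two. Thus a decorated bordism has the same category of factorisations as the underlying bordism. Since $p$ is conservative, an identity bordism has a contractible space of decorations extending $X$.

Labellings of the free boundary by a set $\Lambda$ satisfy these conditions. So do lifts of the tangent bundle along a map $B\to BSO(n)$. Indeed, both kinds of structure restrict and glue, are given separately on each component, and extend uniquely up to contractible choice from one end of an invertible bordism.

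The subcategories $\OC$, $\sO$, $\Call$, $\sC$ are defined by conditions on the underlying manifolds. These conditions are unchanged by composition with invertible bordisms. The duality maps are bent cylinders, so $\sO$ and $\Call$ are rigid. By (3), every object is the tensor product of an open object and finitely many connected closed ones.

\subsection{Twisted coefficients}\label{sec:twist}

Let $G$ be the monoidal groupoid of graded lines over $\K$. The graded determinant $\det(W)$ of the cohomology of $W$ relative to its outgoing boundary is multiplicative under gluing and disjoint union. So $\det^{-d}$ is a monoidal functor from any decorated bordism category to $BG$.

The fibre of this functor has as objects the pairs $(X,g)$ with $g\in G$. It is rigid, and has the same slices as the original category, so it is again a decorated bordism category. A theory with coefficients in $\det^d$ is a theory on this fibre, together with an identification of its restriction to the objects $(\one,g)$ with the functor $G\to D(\K)$.

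These objects are both open and closed. They are invertible, so a map $\phi$ is an equivalence on them. Taking fibres over the given functor $G\to D(\K)$, we see that theorem A holds with coefficients in $\det^d$.

For $n=2$ this gives the TCFTs of dimension $d$ of \cite{Cos}, with one difference of convention. There the moduli stacks of the disc and the annulus with entirely free boundary are replaced by points, whereas we follow \cite{BSZ} and keep them. A theory in the sense of \cite{Cos} gives one in our sense by pulling back, and this is all we use.

\section{Some homotopical algebra for monoidal functors}\label{sec:alg}

\subsection{Day convolution}

We recall some standard facts; see \cite{Gla}, \cite[\S2.2.6]{HA} and \cite[\S3]{Nik}. For a small monoidal category $\sX$, the category $\Fun(\sX,\V)$ is monoidal under Day convolution. It is generated under colimits by the functors $\sX(x,-)\otimes v$, and $\sX(x,-)\otimes\sX(x',-)=\sX(x\otimes x',-)$. Its commutative algebras are the lax monoidal functors.

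If $f$ is a monoidal functor then $f_!$ is monoidal, and the adjunction $f_!\dashv f^*$ passes to commutative algebras. In particular the colimit of a lax monoidal functor is a commutative algebra, and algebra maps out of it are monoidal cocones. Finally, a monoidal transformation between strong functors on a rigid category is an equivalence.

\begin{lemma}\label{lem:rigid}
Let $\iota:\sX\to\sY$ be monoidal with $\sX$ rigid. Let $A:\sX\to\V$ be strong, let $F:\sY\to\V$ be lax monoidal, and let $A\to\iota^*F$ be a monoidal transformation. Then the action map $A(x)\otimes F(y)\to F(\iota x\otimes y)$ is an equivalence.
\end{lemma}

\begin{proof}
Omitting $\iota$, consider
\[
F(x\otimes y)\to A(x)\otimes A(x^\vee)\otimes F(x\otimes y)\to A(x)\otimes F(x^\vee\otimes x\otimes y)\to A(x)\otimes F(y),
\]
given by $A(\coev)$, the action, and $F(\ev\otimes\id)$. Its two composites with the action map are obtained by applying $F(-\otimes y)$ and $A(-)\otimes F(y)$ to the triangle identity for $x$. So it is an inverse.
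\end{proof}

\subsection{A criterion for sewing}

\begin{proposition}\label{prop:sew}
Let $\iota:\sX\to\sE\leftarrow\sD:J$ be monoidal functors, with $\sX$ rigid, such that every object of $\sE$ has the form $\iota M\otimes JN$. Let $A:\sX\to\V$ be strong and put $Q=\iota_!A$. Suppose that the natural map
\begin{equation}\label{eq:proj}
F\otimes J^*Q\to J^*(J_!F\otimes Q)
\end{equation}
is an equivalence for every $F\in\Fun(\sD,\V)$. Then $J^*$ is an equivalence from strong functors on $\sE$ under $Q$ to strong functors on $\sD$ under $J^*Q$.
\end{proposition}

\begin{proof}
The functor $J^*$ from $Q$-modules to $J^*Q$-modules has the monoidal left adjoint
\[
LZ=J_!Z\otimes_{J_!J^*Q}Q .
\]
On a free module the unit $Z\to J^*LZ$ is \eqref{eq:proj}. Both functors preserve colimits, so the unit is always an equivalence. The adjunction passes to commutative algebras.

Let $Z$ be a strong $J^*Q$-algebra. Then $J^*LZ=Z$ is strong, and in particular $LZ(\one)=\one$. Lemma \ref{lem:rigid} gives $A(M)\otimes LZ(Y)\simeq LZ(\iota M\otimes Y)$ for all $Y$. Taking $Y=\one$ gives $A(M)\simeq LZ(\iota M)$. So the structure map of $LZ$ is an equivalence if one factor comes from $\sX$, or if both come from $\sD$. By the hypothesis on objects, $LZ$ is strong.

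Now let $\Phi$ be a strong $Q$-algebra. The counit $LJ^*\Phi\to\Phi$ is an equivalence on the objects $JN$, because the unit is an equivalence. By lemma \ref{lem:rigid} it is an equivalence on all objects $\iota M\otimes JN$.
\end{proof}

\subsection{Extending to a rigid category}

Let $\sY$ be a small rigid category. Let $k:\sX\to\sY$ be the inclusion of a monoidal subcategory which contains all objects and all evaluation maps. Put
\[
\sM=\sY_{\one/}\times_{\sY}\sX .
\]
This is a monoidal category, whose objects are the morphisms $W:\one\to\partial W$ of $\sY$. We write $\partial:\sM\to\sX$ for the projection.

\begin{proposition}\label{prop:unfold}
Let $\V_0$ be a small idempotent complete monoidal category and $Z:\sX\to\V_0$ a strong functor. Consider pairs $(Y,\psi)$, where $Y:\sY\to\V_0$ is strong and $\psi:k^*Y\to Z$ is a monoidal transformation. The formula $z_W=\psi\circ Y(W)$ gives an equivalence from the space of such pairs to the space of monoidal transformations $z:\one\to Z\circ\partial$ of functors on $\sM$.
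\end{proposition}

\begin{proof}
Pass to opposite categories, and embed $\V_0^{\op}$ in its category of presheaves $\mathcal U$. We regard $Z$ as a functor $\sX^{\op}\to\mathcal U$. Then $Q=k_!Z$ is a commutative algebra in $\Fun(\sY^{\op},\mathcal U)$, and a pair $(Y,\psi)$ is a strong commutative $Q$-algebra with values in $\V_0^{\op}$. Put $R=Q(\one)$.

The evaluation map of $y$ becomes a coevaluation $c:\one\to y\otimes y^\vee$ lying in $\sX^{\op}$. Let $e:y^\vee\otimes y\to\one$ be its partner in $\sY^{\op}$. For a $Q$-module $F$, the maps $Z(c)$, the action and $F(e)$ give
\[
F(y)\to Z(y)\otimes Z(y^\vee)\otimes F(y)\to Z(y)\otimes F(y^\vee\otimes y)\to Z(y)\otimes F(\one).
\]
Following this by the action gives $F$ applied to a triangle identity. So $F(y)$ is a retract of $Z(y)\otimes F(\one)$, naturally in $F$. Therefore evaluation at $\one$ is conservative on $Q$-modules.

Evaluation at $\one$ takes commutative $Q$-algebras to commutative $R$-algebras. Its left adjoint is $R'\mapsto Q\otimes_RR'$, which is computed pointwise, so the unit is an equivalence. By conservativity the adjunction is an equivalence.

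Suppose that $Y$ is a commutative $Q$-algebra whose unit $\one\to Y(\one)$ is an equivalence. For each $y'$, the map of $Q$-modules
\[
Y(-)\otimes Y(y')\to Y(-\otimes y')
\]
is an equivalence at $\one$, hence everywhere. So $Y$ is strong. Its values are retracts of those of $Z$, so they lie in $\V_0^{\op}$. We conclude that the space of pairs $(Y,\psi)$ is the space of algebra maps $R\to\one$.

The maps $Z(\partial W)\to Q(\partial W)\to Q(\one)$ form a monoidal cocone on $\sM^{\op}$. By the pointwise formula for $k_!$, the resulting algebra map
\begin{equation}\label{eq:R}
\colim_{\sM^{\op}}Z\circ\partial\to R
\end{equation}
is an equivalence. So algebra maps $R\to\one$ are monoidal cocones with vertex $\one$. Back in $\V_0$, these are the transformations $z$.
\end{proof}

\section{Arcs, collars and discs}\label{sec:geo}

We use Lurie's form of the Seifert-van Kampen theorem \cite[A.3.1]{HA}. Let $U\mapsto X_U$ be an order-preserving map from a poset to the open subsets of a space $X$. Suppose that for each $x\in X$ the subposet $\{U\mid x\in X_U\}$ is weakly contractible. Then $\colim_UX_U\to X$ is a weak equivalence. Recall that our colimits are homotopy colimits.

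\subsection{Arcs}\label{sec:arcs}

Let $N$ be a closed connected component of the outgoing boundary of a bordism $W$, and let $F$ be the interior of the free boundary. Let $P(N)$ be the poset of non-empty finite subsets of $N$.

For $S\in P(N)$, let $\Arc_S(W)$ be the space of systems of disjoint smooth embedded arcs, one from each point of $S$ to $F$. The arcs are unparameterised, transverse to $\partial W$ at their ends, and otherwise in the interior. Forgetting arcs makes this a functor on $P(N)^{\op}$.

\begin{proposition}\label{prop:arcs}
If the component of $W$ containing $N$ meets $F$, then $\colim_{S\in P(N)^{\op}}\Arc_S(W)$ is contractible.
\end{proposition}

\begin{proof}
We may assume that $W$ is connected. Fix a volume form $\omega$. Let $\Omega$ be the space of smooth vector fields $v$ on $W$ such that
\begin{itemize}
\item $v$ is divergence-free;
\item $v$ vanishes on $\partial W\setminus(N\cup F)$;
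\item $v$ nowhere points outwards along $N$, and has positive total inward flux through $N$.
\end{itemize}
This is a convex set. Call $x\in N$ \emph{good} for $v$ if $v(x)$ is transverse to $N$ and the trajectory of $x$ stays in the interior until it meets $F$, transversally and in finite time. Let $\Omega_S\subset\Omega$ be the open set of fields for which all points of $S$ are good. By uniqueness of trajectories, those of distinct good points are embedded and disjoint. This gives maps $\Omega_S\to\Arc_S(W)$, natural in $S$.

\emph{These maps are weak equivalences.} The fibre over a system $\gamma$ consists of the $v\in\Omega$ which are positive multiples of the tangent vector all along $\gamma$. It is convex. To find a point in it, choose disjoint tubes $D^{n-1}\times[0,1]$ around the arcs, and let $\iota_v\omega$ be the pull-back of a suitably oriented bump form on $D^{n-1}$, extended by zero. This form is closed, so $v$ is divergence-free.

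By isotopy extension the tubes can be chosen continuously near $\gamma$, so there are local sections. A partition of unity now lifts any family of arc systems parameterised by a disc. A given lift over the boundary sphere is joined to this one by a linear homotopy in the fibres. This proves the claim. It also shows that $\Omega$ is non-empty, hence contractible.

\emph{Every $v\in\Omega$ has a good point.} Let $N_+\subset N$ be the non-empty open set where $v$ points strictly inwards, with the positive measure $\nu=|\iota_v\omega|$. Extend $v$ to a compactly supported field on an open manifold containing $W$, with flow $\varphi$. The map $f(x,t)=\varphi_t(x)$ is a local diffeomorphism on $N_+\times\mathbb R$.

Let $\tau(x)\in(0,\infty]$ be the first positive time at which the trajectory of $x\in N_+$ meets $\partial W$. On the region $0<t<\tau(x)$ the map $f$ is injective. Since $v$ is divergence-free, it pulls back the volume measure to $\nu\times dt$ there. Therefore
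\[
\int_{N_+}\tau\,d\nu\le\operatorname{vol}(W)<\infty ,
\]
and $\tau$ is finite almost everywhere. When $\tau(x)$ is finite the endpoint lies in $N\cup F$, because $v$ vanishes on the rest of $\partial W$.

The set $f^{-1}(N\cup F)$ is a hypersurface in $N_+\times\mathbb R$. Its projection to $N_+$ is critical exactly at the points where $v$ is tangent to $N\cup F$. By Sard's theorem almost every trajectory therefore leaves $W$ transversally. It cannot do so through $N$, so almost every point of $N_+$ is good.

Thus for each $v$ the poset of $S$ with $v\in\Omega_S$ is non-empty and closed under unions, hence weakly contractible. The Seifert-van Kampen theorem gives
\[
\colim_S\Arc_S(W)\simeq\colim_S\Omega_S\simeq\Omega\simeq *. \qedhere
\]
\end{proof}

Let $T_S:N_S\to N$ be the bordism formed from a collar of $N$ by attaching a tube $D^{n-1}\times[0,1]$ at each point of $S$, with the far ends of the tubes as free boundary. By the uniqueness of collars and tubular neighbourhoods, taking the cores of the tubes gives a natural weak equivalence
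\begin{equation}\label{eq:cores}
\Emb_N(T_S,W)\simeq\Arc_S(W).
\end{equation}
There is no choice of framing, as the tubes are fixed along $N$. So $T_S$ represents $\Arc_S$. By theorem \ref{thm:slice} and the Yoneda lemma, $S\mapsto T_S$ is a functor $P(N)^{\op}\to\Bord_{/N}$.

Now let $N$ be decorated. Let $I(N)\to P(N)^{\op}$ be the pull-back of the left fibration $\OCall_{/N}\to\Bord_{/pN}$. Its objects are pairs $(S,\ell)$ with $\ell$ a decoration of $T_S$. This is the index category in \eqref{eq:HH}. We write $T_{S,\ell}:N_{S,\ell}\to N$ for the decorated bordism; its source is open.

\begin{lemma}\label{lem:arcs}
For $M$ open, $N$ closed and connected, and $Y$ arbitrary, composition with $T_{S,\ell}\otimes\id_Y$ gives an equivalence
\[
\colim_{(S,\ell)\in I(N)}\OC(M,N_{S,\ell}\otimes Y)\to\OC(M,N\otimes Y).
\]
\end{lemma}

\begin{proof}
The fibre over $W$ is the colimit of the spaces of factorisations $W=(T_{S,\ell}\otimes\id_Y)\circ U$. Such a $U$ automatically lies in $\OC$. Indeed, each of its components either meets $N_S$, and so has free boundary, or is a component of $W$ with a collar removed.

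Take the colimit over $\ell$ first. By conditions (1) and (2) of definition \ref{def:dec}, this gives the space of undecorated factorisations. Collars of $Y$ form a contractible space, so by \eqref{eq:cores} this is $\Arc_S(W)$, naturally in $S$. Since $M$ is open and $W$ lies in $\OC$, every component of $W$ has free boundary. So the fibre is contractible by proposition \ref{prop:arcs}.
\end{proof}

\subsection{Collars}

\begin{lemma}\label{lem:collar}
Let $(\sD,\sE)$ be either $(\sC,\OC)$ or $(\Call,\OCall)$. For $K,N$ closed and $M$ open, the map
\[
\int^{L\in\sC}\sD(K\otimes L,N)\times\OC(M,L)\to\sE(K\otimes M,N)
\]
which sends $(U,T)$ to $U\circ(\id_K\otimes T)$ is an equivalence.
\end{lemma}

\begin{proof}
The fibre over $W$ is the classifying space of the category $\mathcal T$ of factorisations $W=U\circ(\id_K\otimes T)$ with $T$ in $\OC$ and $U$ in $\sD$. Its morphisms are given by morphisms $L\to L'$ of $\sC$. By definition \ref{def:dec}, $\mathcal T$ is unchanged if we forget the decorations.

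Let $F$ now denote the whole free boundary of $W$. By theorem \ref{thm:slice}, an object of $\mathcal T$ is a bordism $T$ embedded in $W$ relative to $M$, which contains $F$, and each of whose components meets $M\cup F$. The condition on the complement $U$ is then automatic. It has no free boundary, and a component of $U$ which misses $L$ is a component of $W$ which misses $M\cup F$. When $W$ lies in $\OC$, such a component meets $K$.

Similarly, every embedding $T\to T'$ over $W$ is a morphism of $\mathcal T$. Its complement has no free boundary, and a component of the complement missing $L$ would be a component of $T'$ missing $M\cup F$.

Since $K$ and $N$ are closed, $M\cup F$ is a union of components of $\partial W$. A collar $T_0$ of it is an object of $\mathcal T$. The space $\mathcal T(T_0,T)$ is the homotopy fibre of
\[
\Emb_M(T_0,T)\to\Emb_M(T_0,W)
\]
over the inclusion. Only the components consisting of embeddings which map $F$ onto $F$ are relevant. By uniqueness of collars, restriction identifies these, on either side, with the space of diffeomorphisms of $F$ fixing $\partial F$ and preserving orientation. So the fibre is contractible, and $T_0$ is an initial object of $\mathcal T$.
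\end{proof}

\subsection{Discs}\label{sec:discs}

Let $\sM=\Call_{\one/}\times_{\Call}\sC$. By theorem \ref{thm:slice}, its objects are decorated compact $n$-manifolds. Its morphisms are the embeddings whose complement lies in $\sC$, that is, the embeddings which are surjective on $\pi_0$. Let $\sP\subset\sM$ be the full monoidal subcategory of disjoint unions of discs.

\begin{lemma}\label{lem:discs}
The inclusion $\sP^{\op}\to\sM^{\op}$ is cofinal.
\end{lemma}

\begin{proof}
This is a form of the contractibility of the Ran space; compare \cite[\S5.5]{HA}. We must show that $\sP_{/W}$ is weakly contractible for each $W$. We may forget the decorations, and assume that $W$ is connected. Writing $\Emb^s$ for $\pi_0$-surjective embeddings, the classifying space is $\colim_{D\in\sP^{\op}}\Emb^s(D,W)$.

Let $\mathcal J$ be the poset of open subsets of the interior of $W$ which are non-empty finite disjoint unions of open discs, ordered by $\pi_0$-surjective inclusion. Given a non-empty finite set $x$ in the interior, the $U\in\mathcal J$ which contain $x$ and have a point of $x$ in each component form a cofiltered poset.

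The Seifert-van Kampen theorem, applied to framed configuration spaces, therefore gives $\colim_U\Emb^s(D,U)\simeq\Emb^s(D,W)$. Each $\Emb^s(-,U)$ is representable, so its colimit over $\sP^{\op}$ is a point. Exchanging colimits, $\sP_{/W}$ has the homotopy type of $\mathcal J$.

Let $\Ran(X)$ be the space of non-empty finite subsets of $X$. It is weakly contractible when $X$ is a connected manifold \cite[5.5.1.6]{HA}. Each $U=\coprod U_a$ in $\mathcal J$ gives a weakly contractible open subset $\prod\Ran(U_a)$ of the Ran space of the interior of $W$. A second application of the Seifert-van Kampen theorem shows that $\mathcal J$ is weakly contractible.
\end{proof}

By definition \ref{def:dec}, decorations form a presheaf on $n$-manifolds which takes disjoint unions to products. On unions of discs it is thus determined by the $SO(n)$-space of decorations of one disc, or equivalently by a map $B\to BSO(n)$. So $\sP$ is the monoidal envelope of $\mathbb E_B^{\mathrm{nu}}$, the operad of little $n$-discs with tangential structure $B$ \cite[\S5.4.2]{HA} with its nullary operations removed.

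An algebra $a$ over this operad has an underlying non-unital $\mathbb E_n$-algebra $a_b$ for each decorated disc $b\in B$. A \emph{quasi-unit} of $a_b$ is a map $\one\to a_b$ which is a two-sided unit in the homotopy category. It is unique up to homotopy if it exists.

\begin{lemma}\label{lem:units}
Suppose that each $a_b$ has a quasi-unit. Then the space of $\mathbb E_B^{\mathrm{nu}}$-algebra maps $z:\one\to a$ for which each $z_b$ is a quasi-unit is contractible.
\end{lemma}

\begin{proof}
An operation of $\mathbb E_B^{\mathrm{nu}}$ with output $b$ is an operation of $\mathbb E_n^{\mathrm{nu}}$ together with a path in $B$ from each input to $b$. So the family of copies of $\mathbb E_n^{\mathrm{nu}}$ parameterised by $B$ is an approximation to $\mathbb E_B^{\mathrm{nu}}$ with the same space of colours, as in the unital case of \cite[\S5.4.2]{HA}. Such an approximation has the same algebras \cite[2.3.3.23]{HA}. Hence the space of all algebra maps $\one\to a$ is the limit over $b\in B$ of the spaces of non-unital $\mathbb E_n$-algebra maps $\one\to a_b$.

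By \cite[5.4.4.5]{HA}, unital $\mathbb E_n$-algebras are equivalent to non-unital ones admitting a quasi-unit, with the maps which preserve quasi-units. Since $\one$ is the initial unital algebra, the maps $\one\to a_b$ which are quasi-units form a contractible space. A limit of contractible spaces is contractible.
\end{proof}

\section{Proof of the main results}

\subsection{The universal theory}\label{sec:pf1}

Let $A$ be an open theory and $\Phi=i_!A$. This is lax monoidal, and $i^*\Phi=A$ because $i$ is fully faithful. In particular $\Phi(\one)=\one$. By lemma \ref{lem:rigid}, $\Phi(M)\otimes\Phi(Y)\simeq\Phi(M\otimes Y)$ for $M$ open.

We have $\Phi(X)=\int^{M\in\sO}\OC(M,X)\otimes A(M)$. So for $N$ closed and connected, lemma \ref{lem:arcs} gives
\[
\Phi(N\otimes Y)\simeq\colim_{I(N)}\Phi(N_{S,\ell}\otimes Y)\simeq\colim_{I(N)}A(N_{S,\ell})\otimes\Phi(Y).
\]
For $Y=\one$ this is \eqref{eq:HH}. For general $Y$ it then says that $\Phi(N)\otimes\Phi(Y)\to\Phi(N\otimes Y)$ is an equivalence. Open objects and connected closed objects generate under $\otimes$, so $\Phi$ is strong. This proves part (1).

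Let us identify \eqref{eq:HH} when $n=2$ and the decorations are D-brane labels, possibly with the twist of section \ref{sec:twist}. The twist is trivial on $T_S$, which retracts onto $N$. Write $\tilde S$ for the preimage of $S$ in the universal cover of the circle.

The space $\Arc_{S'}(T_S)$ has contractible components, indexed by the weakly monotone equivariant maps $\tilde S'\to\tilde S$. So the full subcategory of $\Bord_{/S^1}$ on the $T_S$ is the opposite of the paracyclic category. The functor to it from $P(S^1)^{\op}$ is cofinal by proposition \ref{prop:arcs}, and so is the functor from $\Delta^{\op}$ \cite[Theorem B.3]{NS}. Therefore $\HH(A)(S^1)$ is the realisation of
\[
[q]\mapsto\coprod_{\lambda_0,\dots,\lambda_q}A(\lambda_0,\lambda_1)\otimes\dots\otimes A(\lambda_q,\lambda_0),
\]
where $A(\lambda,\mu)$ is the value on a labelled interval. The face and degeneracy maps come from the discs giving composition and units. This is the Hochschild complex.

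\subsection{Sewing the two sectors}

Let $(\sD,\sE)$ be either of the pairs in lemma \ref{lem:collar}, with inclusions $\iota:\sO\to\sE$, $J:\sD\to\sE$ and $k:\sC\to\sD$. For any functor $A:\sO\to\V$ there is a natural map $k_!j^*i_!A\to J^*\iota_!A$. It is a map of algebras when $A$ is lax monoidal. For $F\in\Fun(\sD,\V)$ consider the composite
\[
F\otimes k_!j^*i_!A\to F\otimes J^*\iota_!A\to J^*(J_!F\otimes\iota_!A).
\]
All the terms preserve colimits in $F$ and in $A$, and commute with tensoring by objects of $\V$. For $F=\sD(K,-)$ and $A=\sO(M,-)$ the composite is the map of lemma \ref{lem:collar}. So it is always an equivalence.

Taking $F$ to be the unit shows that $k_!j^*i_!A\simeq J^*\iota_!A$. It follows that the second arrow, which is \eqref{eq:proj}, is an equivalence for every $F$.

Now let $A$ be an open theory. A strong functor $\Phi$ under $\iota_!A$ is a strong functor with a monoidal transformation $A\to\iota^*\Phi$. This is an equivalence because $\sO$ is rigid, so $\Phi$ is an extension of $A$. A strong functor $Z$ under $J^*\iota_!A\simeq k_!\HH(A)$ is a strong functor with a map $\phi:\HH(A)\to k^*Z$.

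By proposition \ref{prop:sew}, the functor in part (2) is therefore an equivalence on the fibres over each $A$. Open theories form an $\infty$-groupoid, so it is an equivalence. This proves part (2).

\subsection{Removing the boundary condition}

A closed theory which extends to $\Call$ is non-degenerate, since strong functors preserve duals. Conversely, let $Z$ be non-degenerate.

Let $b:\one\to\partial b$ be a disjoint union of decorated discs. The dual bordism $b^\vee:(\partial b)^\vee\to\one$ lies in $\sC$. Define $u_b:\one\to Z(\partial b)$, up to homotopy, by
\[
Z(\ev_{\partial b})\circ(\id\otimes u_b)=Z(b^\vee).
\]
Then $u_{b\otimes b'}=u_b\otimes u_{b'}$. The next two proofs take place in homotopy categories.

\begin{lemma}\label{lem:quasi}
Let $T:\partial b\otimes N\to N$ be a morphism of $\sC$ such that $T\circ(b\otimes\id)=\id_N$ in $\Call$. Then $Z(T)\circ(u_b\otimes\id)=\id$.
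\end{lemma}

\begin{proof}
Regard $T$ as a bordism $T':N^\vee\otimes N\to(\partial b)^\vee$. Filling in the discs gives a cylinder, so $T'$ lies in $\sC$ and $b^\vee\circ T'=\ev_N$. Up to the order of the factors,
\[
\ev_N\circ(\id\otimes T)=\ev_{\partial b}\circ(T'\otimes\id)
\]
in $\sC$. Apply $Z$ and insert $u_b$. This gives
\[
Z(\ev_N)\circ\bigl(\id\otimes(Z(T)\circ(u_b\otimes\id))\bigr)=Z(b^\vee)\circ Z(T')=Z(\ev_N).
\]
The lemma follows because $Z(\ev_N)$ is perfect.
\end{proof}

The restriction of $Z\circ\partial$ to $\sP$ is an $\mathbb E_B^{\mathrm{nu}}$-algebra $a$ with $a_b=Z(\partial b)$. Applying the lemma to a disc with two smaller discs removed, we see that $u_b$ is a quasi-unit of $a_b$.

\begin{lemma}\label{lem:invertible}
Let $Y$ be a full closed theory and $\psi:Y|_{\sC}\to Z$ a map of closed theories. Then $\psi$ is an equivalence if and only if $z_b=\psi\circ Y(b)$ is a quasi-unit for every decorated disc $b$.
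\end{lemma}

\begin{proof}
The map $Y(b)$ is a quasi-unit of $Y(\partial b)$, so the condition is necessary. Suppose it holds. Then $z_b=u_b$ for all unions of discs $b$. Define $r:Z(N)\to Y(N)$ by
\[
r=(\id\otimes Z(\ev_N))\circ(\id\otimes\psi_{N^\vee}\otimes\id)\circ(Y(\coev_N)\otimes\id).
\]
Since $\psi$ preserves the pairings, $r\circ\psi_N=\id$.

Remove a disc from each component of $\coev_N$, to write $\coev_N=U\circ b$ with $U$ in $\sC$. By naturality $\psi\circ Y(\coev_N)=Z(U)\circ u_b$. Hence
\[
\psi_N\circ r=Z(T)\circ(u_b\otimes\id),\qquad T=(\id\otimes\ev_N)\circ(U\otimes\id).
\]
The triangle identity says that $T\circ(b\otimes\id)=\id_N$. So $\psi_N\circ r=\id$ by lemma \ref{lem:quasi}.
\end{proof}

Let $\V_0\subset\V$ be the full subcategory of retracts of values of $Z$. Every extension of $Z$ lands in $\V_0$, because $\sC$ contains all the objects of $\Call$. By proposition \ref{prop:unfold}, pairs $(Y,\psi)$ are equivalent to monoidal transformations $\one\to Z\circ\partial$ on $\sM$.

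By lemma \ref{lem:discs}, restricting from $\sM$ to $\sP$ does not change the commutative algebra \eqref{eq:R}. So pairs $(Y,\psi)$ are equivalent to $\mathbb E_B^{\mathrm{nu}}$-algebra maps $z:\one\to a$.

The extensions of $Z$ are the pairs with $\psi$ an equivalence. By lemma \ref{lem:invertible} they correspond to the maps for which each $z_b$ is a quasi-unit. By lemma \ref{lem:units} these form a contractible space. This proves part (3) for closed theories.

Finally, the two equivalences in part (2) are compatible with restriction, and $\phi$ involves only the restriction of $Z$ to $\sC$. So the full extensions of an open-closed theory are the same as the full extensions of its closed part. This completes the proof of theorem A.

\section{Appendix}

Let $\A$ be a dg category whose morphism complexes have finite-dimensional homology. For a bimodule $P$ write $P^*(x,y)=P(y,x)^*$ for the linear dual. Assume that $\A^*$ is quasi-isomorphic to a shift of $\A$, as holds for a dg model of a Calabi-Yau $A_\infty$ category.

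Recall that $\A$ is \emph{smooth} if it is a perfect bimodule over itself. The Mukai pairing is the map
\[
HH_*(\A)\otimes HH_*(\A)\to HH_*(\Perf\K)=\K
\]
induced by the functor $\A^{\op}\otimes\A\to\Perf\K$ which sends $(x,y)$ to $\A(x,y)$.

\begin{proposition}
The Mukai pairing is perfect if and only if $\A$ is smooth.
\end{proposition}

\begin{proof}
If $\A$ is smooth this is Shklyarov's theorem \cite{Shk}; see also \cite[Proposition 5.24]{She}.

For the converse we introduce coefficients. For a bimodule $P$ put
\[
P^\dagger(x,y)=\RHom_{\A}(P(y,-),\A(x,-)),
\]
so that $\A^\dagger=\A$. Evaluation gives a map of bimodules over $\A^{\op}\otimes\A$,
\[
P^\dagger(x',x)\otimes P(y,y')\to\Hom(\A(x,y),\A(x',y')),
\]
and hence a pairing $HH_*(\A,P)\otimes HH_*(\A,P^\dagger)\to\K$. For $P=\A$ this is the Mukai pairing. For a map $f:P\to P'$ we have $\langle f\alpha,\beta\rangle=\langle\alpha,f^\dagger\beta\rangle$.

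If $P(x,y)=\A(x,\lambda)\otimes\A(\mu,y)$, then $(P^\dagger)^*(x,y)=\A(x,\lambda)\otimes\A(y,\mu)^*$, which is a shift of $P$. So the exact functor $P\mapsto(P^\dagger)^*$ preserves perfect bimodules.

For any bimodule $Q$, homogeneous linear functionals on $HH_*(\A,Q)$ are the same as homogeneous maps $\A\to Q^*$ in the derived category of bimodules. Suppose that the Mukai pairing is perfect. Then the isomorphism from $\A$ to a shift of $\A^*$ corresponds to $\langle\alpha,-\rangle$ for some class $\alpha$.

Since $\A$ is a filtered colimit of perfect bimodules, $\alpha$ lifts along some map $f:P\to\A$ with $P$ perfect. The functional then factors through $f^\dagger$. Hence the isomorphism factors through a shift of $(P^\dagger)^*$. So $\A$ is a retract of a perfect bimodule, and is smooth.
\end{proof}

\begin{thebibliography}{GMTW}

\bibitem[BSZ]{BSZ} S.~Barkan, J.~Steinebrunner and A.~Y.~Zhang, \emph{Open 2D TFTs admit initial open-closed extensions}, arXiv:2509.02553.

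\bibitem[CT]{CT} A.~C\u{a}ld\u{a}raru and J.~Tu, \emph{Effective categorical enumerative invariants}, arXiv:2404.01499.

\bibitem[Cos]{Cos} K.~Costello, \emph{Topological conformal field theories and Calabi-Yau categories}, Adv. Math. 210 (2007), 165--214; arXiv:math/0412149.

\bibitem[GMTW]{GMTW} S.~Galatius, I.~Madsen, U.~Tillmann and M.~Weiss, \emph{The homotopy type of the cobordism category}, Acta Math. 202 (2009), 195--239.

\bibitem[Gan]{Gan} S.~Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.

\bibitem[Gla]{Gla} S.~Glasman, \emph{Day convolution for $\infty$-categories}, Math. Res. Lett. 23 (2016), 1369--1385.

\bibitem[Har]{Har} Y.~Harpaz, \emph{The cobordism hypothesis in dimension 1}, arXiv:1210.0229.

\bibitem[Kon]{Kon} M.~Kontsevich, \emph{Homological algebra of mirror symmetry}, Proceedings of the ICM (Z\"urich, 1994), Birkh\"auser, 1995, 120--139.

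\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Notes on $A_\infty$-algebras, $A_\infty$-categories and non-commutative geometry}, arXiv:math/0606241.

\bibitem[LP]{LP} A.~Lauda and H.~Pfeiffer, \emph{Open-closed strings: two-dimensional extended TQFTs and Frobenius algebras}, Topology Appl. 155 (2008), 623--666.

\bibitem[Laz]{Laz} C.~I.~Lazaroiu, \emph{On the structure of open-closed topological field theory in two dimensions}, Nuclear Phys. B 603 (2001), 497--530.

\bibitem[Lur]{Lur} J.~Lurie, \emph{On the classification of topological field theories}, arXiv:0905.0465.

\bibitem[HA]{HA} J.~Lurie, \emph{Higher Algebra}, September 2017 version.

\bibitem[MS]{MS} G.~Moore and G.~Segal, \emph{D-branes and K-theory in 2D topological field theory}, arXiv:hep-th/0609042.

\bibitem[MW]{MW} L.~M\"uller and L.~Woike, \emph{Categorified open topological field theories}, arXiv:2406.11605.

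\bibitem[Nik]{Nik} T.~Nikolaus, \emph{Stable $\infty$-operads and the multiplicative Yoneda lemma}, arXiv:1608.02901.

\bibitem[NS]{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018), 203--409.

\bibitem[Oca]{Oca} P.~S.~Ocal, \emph{Non-counital Frobenius algebras and QF-3 algebras}, arXiv:2611.16024.

\bibitem[She]{She} N.~Sheridan, \emph{Formulae in noncommutative Hodge theory}, arXiv:1510.03795.

\bibitem[Shk]{Shk} D.~Shklyarov, \emph{Hirzebruch-Riemann-Roch-type formula for DG algebras}, Proc. Lond. Math. Soc. 106 (2013), 1--32.

\bibitem[Ste]{Ste} J.~Steinebrunner, \emph{2-dimensional TFTs via modular $\infty$-operads}, arXiv:2506.22104.

\bibitem[WW]{WW} N.~Wahl and C.~Westerland, \emph{Hochschild homology of structured algebras}, Adv. Math. 288 (2016), 240--307.

\end{thebibliography}

\end{document}
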